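# Matchings, Spins, and Forests as Bernoulli Shifts on Non-Amenable Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every Cayley graph of every non-amenable group, the monomer-dimer model, the plus state of the Ising model, and the free and wired random-cluster measures are isomorphic to Bernoulli shifts, at all temperatures. The same holds for the free and wired uniform spanning forests, unless the graph is a tree, and for finite-range Gibbs measures under Dobrushin's condition. We also show that every equivariant determinantal process becomes Bernoulli after multiplication by a Bernoulli shift of arbitrarily small entropy.

## 1. Introduction

A *Bernoulli shift* over a countable group $\Gamma$ is a family of IID random variables indexed by $\Gamma$, on which $\Gamma$ acts by translation. An invariant process is a *factor of IID* if it is the image of a Bernoulli shift under a measurable map that commutes with $\Gamma$. It is *Bernoulli* if this map can be chosen to be invertible almost everywhere. For $\Gamma=\mathbb Z$, the two notions agree by a theorem of Ornstein (1970), which Ornstein and Weiss (1987) extended to amenable groups. For such groups, the basic models of statistical mechanics are known to be Bernoulli; see Adams (1992), Häggström, Jonasson, and Lyons (2002), and Lyons and Thom (2016).

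On non-amenable groups, many natural processes have been shown to be factors of IID. Lyons and Nazarov (2011) obtained a perfect matching of every bipartite Cayley graph in this way. Häggström, Jonasson, and Lyons (2002) treated the plus state of the Ising model and the random-cluster measures, and OpenAI (2026a) recently treated the free uniform spanning forest and determinantal processes. These results do not give isomorphisms, because Ornstein's theorem fails in general: Popa (2006) found factors of IID that are not Bernoulli. Whether such factors exist for free groups is a question of Bowen, recorded by Lyons (2017). To our knowledge, even the Ising Markov chain on a free group was not known to be Bernoulli at any positive inverse temperature. Our main result is the following.

**Theorem 1.1.** *Let $G$ be a simple Cayley graph of a finitely generated non-amenable group $\Gamma$. Each of the following processes is isomorphic to a Bernoulli shift over $\Gamma$:*

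*(a) the monomer-dimer model on $G$, at every activity $\lambda\in(0,\infty)$;*

*(b) the plus state of the Ising model on $G$, at every inverse temperature $\beta\in[0,\infty)$ and every external field;*

*(c) the free and wired random-cluster measures on $G$, for all $p\in(0,1)$ and $q\ge1$;*

*(d) the free and wired uniform spanning forests of $G$, if $G$ is not a tree;*

*(e) the Gibbs measure of any invariant real-valued finite-range interaction on $\Gamma$, with finitely many states, that satisfies Dobrushin's condition.*

This follows from a general criterion, Theorem 3.2. When $\Gamma$ is sofic, we also identify the entropy of the Bernoulli shift, so that one number classifies all these processes up to isomorphism. Note that (b) and (c) include the critical and low-temperature regimes. The choice of state in (b) matters: at low temperature, the free Ising measure on a tree is not even a factor of IID (see Lyons, 2017).

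For general determinantal processes, we get within an arbitrarily small amount of entropy of the same conclusion.

**Theorem 1.2.** *Let $\Gamma$ be a countable non-amenable group and $Q$ a positive contraction on $\ell^2(\Gamma)$ that commutes with $\Gamma$. The product of the determinantal process with kernel $Q$ and any non-trivial Bernoulli shift of finite entropy is Bernoulli.*

The earlier isomorphism theorems that we know for non-amenable groups concern Bernoulli shifts themselves (Stepin, 1975; Seward, 2022) or algebraic examples (Meesschaert, Raum, and Vaes, 2013; Hayes, 2021; Lind and Schmidt, 2022). For Markov chains over free groups and their classification problem, see Bowen (2010b, 2020).

Here is the idea of the proof. We sample a process $X$ one site at a time in a random order, using one uniform random variable $V_s$ per site. The variables $V_s$ are independent, and they are also conditionally independent given $X$. We recover $X$ by asking a sequence of finite questions about them. Each round of answers is therefore conditionally independent given the earlier rounds, both when $X$ is known and when it is not. This presents one system in two ways, as a Bernoulli shift and as the product of $X$ with a Bernoulli shift of small entropy. Finally, we pay for this small extra factor with independent bits that are already present in $X$.

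Several ingredients are borrowed. The random order is that of percolative entropy (see Austin and Podder, 2018). Recovering a process from its own innovations is the method of Nam, Sly, and Zhang (2022). Applying the theory for $\mathbb Z$ along an element of the full group follows Stepin (1975) and Seward (2022), and markers go back to Keane and Smorodinsky (1979). We do not answer Bowen's question in general, nor do we reach perfect matchings, the limit $\lambda\to\infty$ in (a).

Section 2 constructs the sampler and the isomorphism with a small extra factor. Section 3 removes that factor. Section 4 verifies the hypotheses for the models above, and Section 5 lists some questions.

## 2. Sequential Sampling

Throughout, $\Gamma$ is a countable non-amenable group. It acts, with finitely many orbits and finite stabilizers, on a set $\mathsf S$ of *sites*, such as the vertices or the edges of a Cayley graph. Choose orbit representatives $s_j$, with stabilizers $\Gamma_j$. The *density* of an invariant random function $f$ on $\mathsf S$ is
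$$\langle f_s\rangle:=\sum_j|\Gamma_j|^{-1}\,\mathbf E f_{s_j}.$$
The Mass-Transport Principle says that $\langle\sum_u m(s,u)\rangle=\langle\sum_u m(u,s)\rangle$ for every diagonally invariant random $m\ge0$.

A *system* is a probability-measure-preserving action of $\Gamma$ on a standard space; we identify a process with the system it generates. We write $H$ for Shannon entropy. Three known results will be used.

**Theorem 2.1.** *(i) (Seward, 2022) Bernoulli shifts over $\Gamma$ whose bases have the same entropy are isomorphic.*

*(ii) (Bowen, 2019) Every non-trivial Bernoulli shift over $\Gamma$ has IID uniform $[0,1]$ random variables on $\Gamma$ as a factor.*

*(iii) (Thouvenot, 1975; Kieffer, 1984) Let $\tau$ be an ergodic invertible transformation of $(Y,\nu)$ with finite entropy, and let $q$ map $Y$ measurably to the probability vectors on a finite set. Given $y$, let $(\zeta_n)_{n\in\mathbb Z}$ be independent with laws $q(\tau^ny)$. Then the resulting extension of $\tau$ is isomorphic, by a map that preserves $y$, to the product of $\tau$ with a Bernoulli shift over $\mathbb Z$ of entropy $\int H(q)\,d\nu$.*

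Part (iii) is the special case of the relative isomorphism theorem in which the relative very weak Bernoulli condition holds by conditional independence. By (i), we may write $B(h)$ for the Bernoulli shift with base entropy $h$, and entropies add under finite and countable products. In (ii), we may index the uniform variables by $\mathsf S$ instead: use one family for each orbit, and sum modulo 1 over the cosets of $\Gamma_j$.

Call $Z$ an *independent extension* of a system $Y$ if it is generated by $Y$ and by finite-valued labels on $\mathsf S$ or on $\Gamma$ that are jointly invariant with $Y$ and conditionally independent given $Y$. The *entropy* of the extension is the density of the conditional entropy of a label given $Y$.

**Lemma 2.2.** *Let $Y=Z_0$ be free and ergodic. Let $Z_{i+1}$ be an independent extension of $Z_i$ of entropy $h_i$, with $\sum_i h_i<\infty$. Then the system generated by all the $Z_i$ is isomorphic to $Y\times B(\sum_ih_i)$.*

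*Proof.* It suffices to show that $Z_1\cong Y\times B(h_0)$ by a map that preserves $Y$. Indeed, $Z_1$ is then free and ergodic, and we may iterate.

We may assume that the labels are indexed by $\Gamma$. To see this, fix a Borel injection $\phi\colon Y\to\mathbb R$ and move the label of the site $\gamma s_j$ to the element $\delta\in\gamma\Gamma_j$ that minimizes $\phi(\delta^{-1}y)$. Freeness makes $\delta$ unique, and the entropy is unchanged.

The orbit equivalence relation of $Y$ contains an ergodic hyperfinite subrelation. By Dye's theorem, this is generated by a transformation $\tau$ isomorphic to the dyadic odometer (see Kechris, 2010). Since the action is free, the $\tau$-orbits partition $\Gamma$ into bi-infinite sequences, equivariantly in $y$. Recode the labels along each sequence by Theorem 2.1(iii). Given $y$, the new labels along a sequence are IID with a fixed law of entropy $h_0$, and different sequences are independent. The recoding is equivariant and invertible. ∎

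Let $X$ be an invariant process on $\mathsf S$ with law $\mu$ and values in a finite alphabet $A$ that contains a letter $1$. A *partial configuration* is an element $z$ of $(A\cup\{*\})^{\mathsf S}$. For $R\subseteq\mathsf S$, let $X_R$ equal $X$ on $R$ and $*$ elsewhere. A *rule* is an equivariant Borel assignment of a probability vector $p_s(z)$ on $A$ to each $s$ and $z$, not depending on $z_s$. We consider two classes of processes, each of which comes with a rule.

We call $X$ *monotone* if $A=\{0,1\}$ and there is an equivariant family of strictly positive probability measures $\mu^\Lambda$ on $\{0,1\}^\Lambda$, for finite $\Lambda\subset\mathsf S$, with these properties:

* The conditional law of $\mu^\Lambda$ given the values on any subset is stochastically increasing in those values.
* For $\Lambda\subset\Lambda'$, conditioning $\mu^{\Lambda'}$ to equal $1$ on $\Lambda'\setminus\Lambda$ gives $\mu^\Lambda$.
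* $\mu^\Lambda\to\mu$ as $\Lambda\uparrow\mathsf S$.

Write $\mu^\Lambda_z$ for $\mu^\Lambda$ conditioned to agree with $z$ at its unstarred sites in $\Lambda$. These measures decrease stochastically in $\Lambda$ to a limit $\mu_z$, and they increase in $z$ for the order $0<*<1$. For $z_s=*$, we let $p_s(z)$ be the marginal of $\mu_z$ at $s$.

We call $X$ *Lipschitz* if there are a rule $p$ and a constant $C$ with these properties:

(L1) If the random set $R$ is jointly invariant with $X$, then a.s. for every $s\notin R$, the $\mu$-conditional law of $X_s$ given the observed values on $R_0$ tends to $p_s(X_R)$ along the net of finite sets $R_0\subseteq R$.

(L2) For all jointly invariant random partial configurations $z$ and $z'$,
$$\big\langle\|p_s(z)-p_s(z')\|_1\,\mathbf 1[z_s=z'_s=*]\big\rangle\le C\,\big\langle\mathbf 1[z_s\ne z'_s]\big\rangle .$$

For the rest of this section, $X$ is monotone or Lipschitz. We shall need to sample it in two stages, so we work in the following setting. Let $E$ be a Bernoulli shift, possibly trivial, that is independent of $X$. Let $T\subseteq\mathsf S$ be a factor of $E$, put $Y:=(E,X_T)$, and let $T'\subseteq\mathsf S\setminus T$ be a factor of $Y$. The values on $T$ are known, and those on $T'$ are to be sampled.

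Let $(U_s)_{s\in\mathsf S}$ be IID uniform $[0,1]$ *times*, independent of $(E,X)$. Put
$$R(t):=T\cup\{u\in T':U_u<t\},\qquad z^s:=X_{R(U_s)}.$$

**Lemma 2.3.** *For $s\in T'$, the conditional law of $X_s$ given $(Y,U,z^s)$ is $p_s(z^s)$.*

*Proof.* Suppose that $X$ is Lipschitz. Fix $t$ and work on $\{U_s\ge t\}$. Given $E$, martingale convergence expresses the conditional laws given $X_T$ and finitely many further values as limits of finite conditionings. Given $Y$ and $U$, the set $R(t)$ is fixed, so a second application expresses the conditional law given $X_{R(t)}$ as an iterated limit of finite conditionings. By (L1), this limit is $p_s(X_{R(t)})$. Since $R(t)$ does not depend on the value of $U_s\in[t,1]$, Fubini's theorem lets us take $t=U_s$.

Suppose that $X$ is monotone. It suffices to show that for every $z$ and every set $R$ of starred sites, the conditional law of $\mu_z$ given $X_R$ is $\mu_{z\vee X_R}$, where $z\vee X_R$ combines the two partial configurations. We then apply this twice.

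Let $f$ be increasing and depend only on sites in $\Lambda$. If $R_1$ is finite, $R\cap\Lambda\subseteq R_1\subseteq R$, and $\Lambda'\supseteq\Lambda\cup R_1$, then
$$\mu^{\Lambda'}_{z\vee X_{R_1}}(f)\le\mu^\Lambda_{z\vee X_R}(f).$$
Letting $\Lambda'$, then $R_1$, then $\Lambda$ increase gives $\mu_z(f\mid X_R)\le\mu_{z\vee X_R}(f)$. On the other hand, $\mu^\Lambda_{z\vee X_R}(f)$ is an increasing function of $X_{R\cap\Lambda}$. Its $\mu_z$-expectation is therefore at most its $\mu_z^\Lambda$-expectation, which is $\mu^\Lambda_z(f)$ and tends to $\mu_z(f)$. Thus the two sides of our inequality have the same expectation, so they are equal a.s. ∎

Order $A$ with the letter $1$ first. A probability vector $p$ cuts $[0,1]$ into consecutive intervals of lengths $p(a)$, and so assigns a letter to each point. Two vectors $p$ and $p'$ assign different letters on a set of measure at most $|A|\,\|p-p'\|_1$.

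For $s\in T'$, let $J_s$ be the interval that $p_s(z^s)$ gives to the letter $X_s$. Given $(Y,U,X_{T'})$, choose independent random variables $V_s$, with $V_s$ uniform on $J_s$. If $U_u<U_s$, then $J_u$ is determined by $(Y,U,z^s)$. Hence, by Lemma 2.3, $V_s$ is uniform on $[0,1]$ given $Y$, $U$, $z^s$, and all the earlier $V_u$. We have thus arranged two properties at once:
$$\text{given }(Y,U),\text{ the }V_s\text{ are independent and uniform on }[0,1];\tag{2.1}$$
$$\text{given }(Y,U,X_{T'}),\text{ the }V_s\text{ are independent and uniform on the }J_s.\tag{2.2}$$

The order of the times is dense, so it is not clear that $V$ determines $X$. To prove that it does, fix an integer $K$ and let *layer* $j$ consist of the $s\in T'$ with $\lceil KU_s\rceil=j$. We define $X^K$ layer by layer. Let $w_j$ equal $X$ on $T$, $X^K$ on the layers before $j$, the letter $1$ on layer $j$, and $*$ elsewhere. For $s$ in layer $j$, let $X^K_s$ be the letter that $p_s(w_j)$ assigns to $V_s$.

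**Lemma 2.4.** *As $K\to\infty$, we have $\langle\mathbf 1[s\in T',\,X^K_s\ne X_s]\rangle\to0$.*

*Proof.* Suppose that $X$ is monotone. Induction on the layers shows that $z^s\le w_j$ for $s$ in layer $j$, and hence that $X\le X^K$ on $T'$. For finite $\Lambda$, let $X^\Lambda$ be obtained on $\Lambda\cap T'$ by sampling sequentially from $\mu^\Lambda_{X_T}$, using the same $U$ and $V$. If the sites of $\Lambda\cap T'$ lie in distinct layers, then induction along their order gives $X^K\le X^\Lambda$ there, because $\mu_z\le\mu_z^\Lambda$. Therefore, for $s\in\Lambda$,
$$\mathbf P[s\in T',\,X^K_s\ne X_s]\le\frac{|\Lambda|^2}{K}+\mathbf E\big[\mu^\Lambda_{X_T}[X_s=1]-\mu_{X_T}[X_s=1]\big].$$
Let $K\to\infty$ and then $\Lambda\uparrow\mathsf S$.

Suppose that $X$ is Lipschitz. Let $a_j$ be the density of sites in the first $j$ layers at which $X^K\ne X$. For $s$ in layer $j$, the variable $V_s$ is uniform given $(Y,U,z^s,w_j)$. So the conditional probability of disagreement at $s$ is at most $|A|\,\|p_s(z^s)-p_s(w_j)\|_1$.

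Let $j<K$ and $(j-1)/K<t<j/K$. The joint law of $Y$, $X_{R(t)}$, and $w_j$ off $s$ is the same given $U_s=t$ as given $U_s>j/K$. The latter event has probability $1-j/K$, and on it, a site $s\in T'$ is starred in both configurations. Moreover, $X_{R(t)}$ and $w_j$ differ on a set of density at most $a_{j-1}+\langle1\rangle/K$. Applying (L2) and integrating over $t$, we get
$$a_j-a_{j-1}\le\frac{|A|\,C}{K-j}\Big(a_{j-1}+\frac{\langle1\rangle}{K}\Big).$$
Hence $a_j\le\langle1\rangle K^{-1}e^{|A|C/\alpha}$ for $j\le(1-\alpha)K$. The remaining layers have density at most $(\alpha+1/K)\langle1\rangle$. Let $K\to\infty$ and then $\alpha\to0$. ∎

Taking $E$ trivial, $T=\emptyset$, and $T'=\mathsf S$, we see that $X$ is a function of $(U,V)$, hence a factor of IID. In particular, $Y$ is always ergodic. We now use (2.1) and (2.2) together.

**Proposition 2.5.** *Put $h:=\langle\mathbf 1[s\in T']\,H(p_s(z^s))\rangle$. For every $\epsilon>0$,*
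$$(Y,X_{T'})\times B(\epsilon)\cong Y\times B(h+\epsilon).$$

*Proof.* Let $E'$ be a copy of $B(\epsilon/2)$ independent of $(E,X)$. By Theorem 2.1(ii), we may take $U$ to be a factor of $E'$. Then (2.1) and (2.2) hold with $E'$ in place of $U$.

By Lemma 2.4 and Fano's inequality, there are $K_1<K_2<\cdots$ such that $X^{K_i}\to X$ a.s. on $T'$ and
$$\sum_i\big\langle H(X^{K_i}_s\mid X_s)\big\rangle<\epsilon/2,\tag{2.3}$$
where we set $X_s^K:=X_s$ off $T'$. Let $W$ be the system generated by $Y$, $E'$, and the restrictions to $T'$ of all the $X^{K_i}$. It contains $X_{T'}$.

Reveal the layers of $X^{K_1}$ one after another, then those of $X^{K_2}$, and so on. In each round we ask, for every $s$ in the current layer, which of finitely many intervals contains $V_s$. These intervals are determined by $(Y,E')$ and the earlier answers. Let $I_s$ be the intersection of the intervals reported so far for $V_s$.

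By (2.1) and induction, given $(Y,E')$ and the answers so far, the $V_s$ are independent and uniform on the $I_s$. Thus each round is an independent extension. Its entropy is the density of the resulting increase in $-\log|I_s|$. Writing $I_s^\infty$ for the limiting interval, the total entropy of the rounds is
$$h_1=\big\langle-\mathbf 1[s\in T']\log|I_s^\infty|\big\rangle .$$

Now ask the same questions, but start from $(Y,E',X_{T'})$. By (2.2) and induction, the $V_s$ are at each stage conditionally independent and uniform on the $I_s\cap J_s$. So each round is again an independent extension. The total entropy is now
$$h_2=\Big\langle-\mathbf 1[s\in T']\log\frac{|I^\infty_s\cap J_s|}{|J_s|}\Big\rangle .$$
Since $X_s$ is known from the start, (2.3) gives $h_2<\epsilon/2$.

In particular, $|I_s^\infty|>0$ a.s. By martingale convergence, $V_s$ is uniform on $I^\infty_s$ given $W$. But $J_s$ is determined by $W$ and contains $V_s$, so $I_s^\infty\subseteq J_s$ up to endpoints. Consequently $h_1=h+h_2$.

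Both starting systems are free, since they contain $E'$. The first is ergodic, so Lemma 2.2 gives $W\cong Y\times E'\times B(h+h_2)$. Hence $W$ is ergodic, and so is its factor $(Y,E',X_{T'})$. A second application of Lemma 2.2 gives $W\cong(Y,X_{T'})\times E'\times B(h_2)$. Multiply both descriptions by $B(\epsilon/2-h_2)$. ∎

Let $h(X)$ denote the value of $h$ when $T=\emptyset$ and $T'=\mathsf S$. This is the *percolative entropy* of $X$: the density of the conditional entropy of $X_s$ given the times and the earlier values.

**Corollary 2.6.** *If $X$ is monotone or Lipschitz, then $X\times B(\epsilon)\cong B(h(X)+\epsilon)$ for every $\epsilon>0$.*

## 3. Bernoulli Isomorphisms

To remove the factor $B(\epsilon)$, we must find some exactly independent randomness inside $X$.

Say that $X$ *has a coin* if there are disjoint finite sets $F,N\subset\mathsf S$, a pattern $\rho\in A^N$ of positive probability, and a law $\kappa$ on $A^F$ that is not a point mass, such that the conditional law of $X$ on $F$ given $X$ off $F$ is $\kappa$ whenever $X$ agrees with $\rho$ on $N$. We call the translates $\gamma F$ *windows*. We say that $\gamma$ is *framed* if $X$ agrees with $\gamma\rho$ on $\gamma N$.

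Say that $X$ is *faithful* if for each $g\ne1$ in $\Gamma$, some site $s$ has $\mathbf P[X_s\ne X_{gs}]>0$.

The framed windows cannot all be used, because refilling one may create or destroy other frames. The next lemma selects some that do not interfere with each other.

**Lemma 3.1.** *Let $X$ be a faithful factor of IID that has a coin. There is an equivariant way to mark elements of $\Gamma$, in which the status of each element depends on finitely many sites, such that:*

*(i) marks have positive probability, the windows of marked elements are disjoint, and refilling these windows does not change the marked set;*

*(ii) if $X^\circ$ denotes $X$ with the marked windows erased, then given $X^\circ$, their contents are independent with law $\kappa$;*

*(iii) the system $X^\circ$ is free.*

*Proof.* We use the following property of factors of IID: an event that depends on a bounded number of sites, all tending to infinity, is asymptotically independent of any fixed event. This follows by approximating each $X_s$ by a function of finitely many of the IID variables.

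*An asymmetric frame.* We first enlarge $N$ so that
$$\rho\text{ and }g\rho\text{ disagree at some site whenever }g\ne1\text{ and }gF\cap F\ne\emptyset.\tag{3.1}$$
There are finitely many such $g$. For each one, there are sites $s_n\to\infty$ with $\mathbf P[X_{s_n}\ne X_{gs_n}]$ bounded away from $0$. If the centralizer of $g$ is infinite, translate the site given by faithfulness by elements of the centralizer. Otherwise, choose $\gamma_n$ so that the conjugates $\gamma_n^{-1}g\gamma_n$ are distinct, and put $s_n:=\gamma_ns$ for a site $s$ at which $X_s$ is not constant. By asymptotic independence, for large $n$ we can add $s_n$ and $gs_n$ to $N$, with different values, while keeping the probability of $\rho$ positive. This gives (3.1).

Let $r$ be the probability that $1$ is framed, and let $\theta<1$ be the largest atom of $\kappa$.

*The marks.* Given a large $m$, choose $\gamma_1,\dots,\gamma_m$ so that $N\cup F$ and the sets $\gamma_i(N\cup F)$ are pairwise disjoint, and so that for each $i$, the probability that $1$ and $\gamma_i$ are both framed is at least $r^2/2$. Put
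$$\Lambda:=N\cup\bigcup_{i=1}^m\gamma_i(N\cup F),\qquad D:=\{g: g(\Lambda\cup F)\cap(\Lambda\cup F)\ne\emptyset\}.$$
Then $D$ is symmetric and $m\le|D|=O(m^2)$. Let $\pi$ be a pattern on $\Lambda$ that extends $\rho$, to be chosen below. Call $\gamma$ an *occurrence* if $X$ agrees with $\gamma\pi$ on $\gamma\Lambda$. Mark $\gamma$ if, for every filling of $\gamma F$, the element $\gamma$ is the only occurrence in $\gamma D^2$. Distinct marked elements have disjoint windows.

Refill the window of a marked element $\gamma$. Then $\gamma$ stays marked, and no occurrence is created or destroyed. Any other occurrence $\gamma'$ lies outside $\gamma D^2$. Its status depends only on the set of occurrences and on whether refilling $\gamma'F$ would create an occurrence at some $\delta\in\gamma'D$. For such $\delta$, the set $\delta\Lambda$ misses $\gamma F$. So the marked set is unchanged. Since the status of each element depends on finitely many sites, the same is true when any number of marked windows are refilled. In particular, $X^\circ$ determines the marked set.

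The event that $\gamma$ is marked is determined by $X$ off $\gamma F$ and implies that $\gamma$ is framed. On this event, $X$ off $\gamma F$ determines $X^\circ$ and the contents of all the other marked windows. This proves (ii).

*Marks occur.* Let $I$ be the set of $i$ for which $\gamma_i$ is framed. With probability at least $r^2/4$, the element $1$ is framed and $|I|\ge r^2m/4$. Condition on $I$ and on $X$ off the windows $\gamma_iF$ with $i\in I$. These windows then have independent contents with law $\kappa$.

Fix $\delta\in D^2\setminus\{1\}$ and a filling of $F$, and let $X'$ be the refilled configuration. We bound the conditional probability that
$$X'_{\delta s}=X_s\quad\text{for all }s\in\Lambda.\tag{3.2}$$
If $\delta\gamma_iF$ meets $\gamma_iF$ for some $i\in I$, then (3.2) contradicts (3.1) for $g=\gamma_i^{-1}\delta\gamma_i$. Otherwise, join $i,j\in I$ when $\delta\gamma_iF$ meets $\gamma_jF$ or vice versa. This graph has no loops and has degrees at most $2|F|$, so it has an independent set of size at least $|I|/(2|F|+1)$. Given the other windows, (3.2) prescribes the contents of every window in this set. Its probability is thus at most $\theta^{|I|/(2|F|+1)}$.

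There are $O(m^4)$ choices of $\delta$ and of the filling. Hence, for large $m$, there is positive probability that $1$ is framed and (3.2) fails for all of them. On that event, $1$ is marked for the pattern $\pi=X|_\Lambda$. So some fixed $\pi$ gives marks of positive probability, which completes (i).

*Freeness.* For every $k\ne1$,
$$\mathbf P[X_{ks}\ne X_s\text{ for some }s\in N\cup F]\ge r(1-\theta).\tag{3.3}$$
This follows from (3.1) when $kF$ meets $F$, and from the coin when it does not. The sets $\gamma D$ for marked $\gamma$ are disjoint, so by mass transport, marks have probability at most $1/m$. Thus, for large $m$, (3.3) holds for $X^\circ$ with half the constant, uniformly in $k$.

Now fix $g\ne1$, let $\delta_n\to\infty$ in $\Gamma$, and take $k=\delta_n^{-1}g\delta_n$. The event that $X^\circ_{g\delta_ns}\ne X^\circ_{\delta_ns}$ for some $s\in N\cup F$ has probability at least $r(1-\theta)/2$. It is disjoint from $\{gX^\circ=X^\circ\}$ and asymptotically independent of it. So the latter event is null. ∎

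This brings us to the general criterion.

**Theorem 3.2.** *Let $X$ be monotone or Lipschitz. If $X$ is faithful and has a coin, then $X$ is isomorphic to a Bernoulli shift. If, in addition, $\Gamma$ is sofic, then $X\cong B(h(X))$.*

*Proof.* By Section 2, $X$ is a factor of IID, so Lemma 3.1 applies. Put $b:=\mathbf P[1\text{ is marked}]\,H(\kappa)>0$. The system $X^\circ$ is free and ergodic, and $X$ is an independent extension of it of entropy $b$. By Lemma 2.2,
$$X\cong X^\circ\times B(b).\tag{3.4}$$

Choose a finite symmetric set $D'\ni1$ so large that for $\gamma'\notin\gamma D'$, the window $\gamma'F$ misses both $\gamma F$ and the sites that determine whether $\gamma$ is marked. Put $\eta:=1/|D'|$ and $\epsilon:=\eta b/2$, and let $E$ be a copy of $B(\epsilon)$ independent of $X$. By Theorem 2.1(ii), $E$ has IID uniform labels on $\Gamma$ as a factor. Call $\gamma$ *selected* if its label is the largest in $\gamma D'$. This has probability $\eta$.

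Let $T_1$ be the set of sites outside the windows of the selected elements. Whether a selected element is marked is determined by $(E,X_{T_1})$. Let $T_2$ be the union of the windows of the selected elements that are not marked. Consider
$$Z:=(E,X_{T_1\cup T_2}),$$
which records $E$ and all of $X$ except the windows of elements that are both selected and marked.

Apply Proposition 2.5 with $(T,T')=(T_1,T_2)$, and then with $(T,T')=(\emptyset,T_1)$. For some finite $h'$ and $h''$, we obtain
$$Z\times B(\epsilon)\cong(E,X_{T_1})\times B(\epsilon)\times B(h')\cong E\times B(\epsilon+h'+h'').$$
So $Z\times B(\epsilon)$ is Bernoulli.

On the other hand, $Z$ arises from $X^\circ\times E$ by revealing the windows of the marked elements that are not selected. This is an independent extension of entropy $(1-\eta)b$. By Lemma 2.2 and (3.4),
$$Z\times B(\epsilon)\cong X^\circ\times B\big(\epsilon+(1-\eta)b+\epsilon\big)=X^\circ\times B(b)\cong X.$$
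Therefore $X\cong B(h_0)$ for some finite $h_0$.

By Corollary 2.6, $B(h_0+\epsilon)\cong B(h(X)+\epsilon)$. For sofic groups, base entropy is an isomorphism invariant (Bowen, 2010a), so $h_0=h(X)$. ∎

**Remark 3.3.** When $\Gamma$ is sofic, two processes from Theorem 1.1, possibly on different Cayley graphs of $\Gamma$, are therefore isomorphic iff their percolative entropies agree. For example, consider the zero-field Ising chain on the free group of rank $n\ge2$, with $t:=\tanh\beta\le1/(2n-1)$. It coincides with the plus state. By the formula of Bowen (2010b) for the $f$-invariant of a Markov chain, it is isomorphic to the Bernoulli shift of entropy
$$nH\Big(\frac{1+t}2,\frac{1-t}2\Big)-(n-1)\log2 .$$

## 4. Matchings, Spins, and Forests

We now check the hypotheses of Theorem 3.2 for the processes of Theorem 1.1. Let $d$ be the degree of $G$.

An element $g\ne1$ fixes no vertex, and it fixes at most one edge at each vertex. Hence a process on the vertices or edges is faithful if every single site is the window of a coin. This will be the case in (a), (b), (c), and (e). Also, (L1) holds for any rule that is continuous in $z$ and gives the correct conditional laws when finitely many values are observed.

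*Proof of Theorem 1.1(a).* On a finite graph, the monomer-dimer measure gives a matching $M$ weight proportional to $\lambda^{|M|}$. We use the disagreement paths of van den Berg (1999). Let $M$ and $M'$ be independent samples on finite subgraphs $L$ and $L'$ of $G$. The components of $M\triangle M'$ are alternating paths and cycles.

Explore the component of a given edge one vertex at a time. Unless the path has closed up, the next vertex is unmatched in the relevant matching with conditional probability at least $1/(1+\lambda d)$. So the size of the component has an exponential tail, uniformly in $L$ and $L'$.

If the component of $e$ has no edge in $L\triangle L'$, then exchanging $M$ and $M'$ on it preserves the weight. Therefore
$$\big|\mathbf P[e\in M]-\mathbf P[e\in M']\big|\le\mathbf P[\text{the component of }e\text{ meets }L\triangle L'].\tag{4.1}$$
It follows that every subgraph $L$ of $G$ has an infinite-volume measure, which depends continuously on $L$. Both (4.1) and the tail bound pass to the limit.

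Given $z$ and an edge $s$, star $z_s$. Obtain $L_z$ from $G$ by deleting the unstarred edges and all edges adjacent to an edge with value $1$. Let $p_s(z)$ be the marginal at $s$ of the measure on $L_z$. This rule is continuous and gives the correct finite conditionings, so (L1) holds.

For (L2), note that every edge of $L_z\triangle L_{z'}$ equals or is adjacent to an edge where $z\ne z'$. Let each edge of $L_z\triangle L_{z'}$ send unit mass to every edge of its component. The expected mass sent by such an edge is bounded, so (4.1) and mass transport give (L2).

Finally, if all edges adjacent to $e$ are absent, then $e$ is present with conditional probability $\lambda/(1+\lambda)$. This is a coin. ∎

*Proof of Theorem 1.1(b) and (c).* For the Ising model, let $1$ denote the plus spin and let $\mu^\Lambda$ have plus boundary conditions. For the wired random-cluster measure, let $\mu^\Lambda$ have all edges outside $\Lambda$ open, with a factor $q$ for each finite cluster. For the free measure, take the edges outside $\Lambda$ to be closed and let $1$ denote a closed edge. These measures satisfy the FKG lattice condition (see Grimmett, 2006), so all three processes are monotone.

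A vertex whose neighbors are all plus is a coin for the Ising model. If all other edges at one endpoint of $e$ are closed, then $e$ is open with conditional probability $p/(p+(1-p)q)$, in every finite volume and hence in the limit. This is a coin for both random-cluster measures. ∎

*Proof of Theorem 1.1(e).* Let $c(s,u)$ be the largest total-variation change in the conditional law at $s$ that a change at $u$ can cause. Dobrushin's condition is $\sum_uc(s,u)<1$. It continues to hold when sites are frozen. Let $p_s(z)$ be the marginal at $s$ of the unique Gibbs measure in which the unstarred sites other than $s$ are frozen to $z$. Dobrushin's comparison theorem (Georgii, 2011, Theorem 8.20) gives
$$\|p_s(z)-p_s(z')\|_1\le2\sum_{u:\,z_u\ne z'_u}\ \sum_{n\ge0}c^n(s,u).$$
This implies continuity and, by mass transport, (L2). We may assume that there are at least two states, and then any pattern on the sites that interact with $s$ makes $s$ a coin. ∎

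Spanning forests are determinantal, so we consider that class next. The use of dimension below is in the spirit of Lyons and Thom (2016).

**Lemma 4.1.** *Let $\Gamma$ act on $\ell^2(\mathsf S)$ by permuting the coordinates, possibly with signs, and let $\mathcal H$ be a closed invariant subspace. The determinantal process whose kernel is the orthogonal projection onto $\mathcal H$ is Lipschitz.*

*Proof.* For $R\subseteq\mathsf S$, let $\Pi_R$ be the projection onto $\ell^2(R)$. Suppose that $z$ equals $1$ on $P$, equals $0$ on $O$, and is starred elsewhere. Put
$$\mathcal H_z:=\overline{\Pi_{O^c}(\mathcal H\cap\ker\Pi_P)}.$$
For starred $s$, let $p_s(z)$ give the letter $1$ the probability
$$p(P,O):=\sup\big\{|f(s)|^2: f\in\mathcal H,\ \Pi_Pf=0,\ \|\Pi_{O^c}f\|\le1\big\}.$$
This is the diagonal entry at $s$ of the projection onto $\mathcal H_z$. It decreases with $P$ and increases with $O$. For finite $P$ and $O$, it is the correct conditional probability whenever the conditioning has positive probability (Lyons, 2003, Section 6).

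The von Neumann dimension of an invariant random closed subspace is the density of the diagonal of its projection. It satisfies the rank-nullity formula for bounded equivariant operators. Hence, for invariant $z$,
$$\dim\mathcal H_z=\dim(\mathcal H\cap\ker\Pi_P)-\dim(\mathcal H\cap\ell^2(O)).\tag{4.2}$$

For (L1), take finite sets $P_0\subseteq P_1\subseteq P$ and $O_0\subseteq O_1\subseteq O$. Then
$$p(P,O_0)\le p(P_1,O_1)\le p(P_0,O).$$
The left side tends to $p(P,O)$ as $O_0\uparrow O$, directly from the definition. Put $\mathcal K:=\overline{\Pi_{O^c}\mathcal H}$. Since $\ker\Pi_{P_0}$ has finite codimension, the right side is the diagonal entry for $\mathcal K\cap\ker\Pi_{P_0}$. As $P_0\uparrow P$, it tends to the diagonal entry for $\mathcal K\cap\ker\Pi_P$. This space contains $\mathcal H_z$. Because $\overline{\Pi_P\mathcal K}=\overline{\Pi_P\mathcal H}$, its dimension is
$$\dim\mathcal H-\dim(\mathcal H\cap\ell^2(O))-\dim\overline{\Pi_P\mathcal H},$$
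which equals (4.2). So the two spaces coincide a.s., and (L1) follows.

For (L2), let $\Delta$ be the set where $z\ne z'$. Obtain $z^0$ and $z^1$ from $z$ by setting all of $\Delta$ to $0$ and to $1$, respectively. At a site starred in both $z$ and $z'$, the probabilities for $z$ and $z'$ lie between those for $z^1$ and $z^0$. By (4.2),
$$\dim\mathcal H_{z^0}-\dim\mathcal H_{z^1}\le\langle\mathbf 1_\Delta\rangle .$$
Thus (L2) holds with $C=2$. ∎

*Proof of Theorem 1.2.* The operator
$$\begin{pmatrix}Q&\sqrt{Q(I-Q)}\\ \sqrt{Q(I-Q)}&I-Q\end{pmatrix}$$
is an equivariant projection on $\ell^2(\Gamma\times\{1,2\})$. Its determinantal process restricts on $\Gamma\times\{1\}$ to the one with kernel $Q$. Use Lemma 4.1 and Proposition 2.5 with $E$ trivial, $T=\emptyset$, and $T'=\Gamma\times\{1\}$. ∎

*Proof of Theorem 1.1(d).* Both forests are limits of uniform spanning trees of finite graphs, and both are determinantal with equivariant projection kernels (Benjamini, Lyons, Peres, and Schramm, 2001). By Lemma 4.1, they are Lipschitz.

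To find a coin, take a cycle, a vertex $v$ on it, and its two edges $e$ and $f$ at $v$. Let $F:=\{e,f\}$. The pattern $\rho$ requires the other edges of the cycle to be present. In the wired case, it also requires all other edges at $v$ to be absent. In the free case, it requires this only of the other edges at $v$ in the 2-connected block of the cycle. In a large finite approximation, a spanning tree that shows $\rho$ contains exactly one of $e$ and $f$, and exchanging them gives another such tree. So in the limit, the two possibilities are equally likely given all other edges.

It remains to see that $\rho$ has positive probability. Impose its conditions one at a time, starting with the edges that must be present. By Kirchhoff's formula, each of these is present with conditional probability bounded below. An edge $[v,w]$ that must be absent is absent with conditional probability $1/(1+\mathcal R)$, where $\mathcal R$ is the effective resistance between $v$ and $w$ in the current network without that edge. This resistance is bounded uniformly over large finite approximations:

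* In the free case, the block stays connected when $v$ is removed, so a fixed finite path joins $w$ to $v$ through $e$.
* In the wired case, every component of $G-v$ is infinite and non-amenable, hence transient. So both $w$ and the other endpoint of $e$ have bounded resistance to the wired boundary.

Finally, any $g\ne1$ moves one of $e$ and $f$, say $e$. The variables $X_e$ and $X_{ge}$ are non-constant and non-positively correlated, so they are not a.s. equal. Thus the forests are faithful, and Theorem 3.2 applies. ∎

## 5. Open Questions

The factor of Lyons and Nazarov (2011) on a regular tree produces the unique automorphism-invariant random perfect matching. Is this process Bernoulli for the action of a free group? Our Lipschitz constant for the monomer-dimer model tends to infinity with $\lambda$, and a perfect matching of a tree has no coin, so both halves of our argument would need to change.

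OpenAI (2026b) proved that the free Ising measure on the $d$-regular tree is a factor of IID exactly when $\tanh\beta\le(d-1)^{-1/2}$. On a free group, Theorem 1.1 makes it Bernoulli when $\tanh\beta\le(d-1)^{-1}$. Is it Bernoulli in between? A negative answer would settle Bowen's question.

Finally, can the coin be dispensed with? That is, if $X\times B(\epsilon)$ is Bernoulli for every $\epsilon>0$, must $X$ be Bernoulli? A positive answer would remove the extra factor from Theorem 1.2 and would cover the wired spanning forest of a tree.

## References

Adams, S. (1992). Følner independence and the amenable Ising model. *Ergodic Theory Dynam. Systems* **12**, 633–657.

Austin, T. and Podder, M. (2018). Gibbs measures over locally tree-like graphs and percolative entropy over infinite regular trees. *J. Stat. Phys.* **170**, 932–951.

Benjamini, I., Lyons, R., Peres, Y., and Schramm, O. (2001). Uniform spanning forests. *Ann. Probab.* **29**, 1–65.

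van den Berg, J. (1999). On the absence of phase transition in the monomer-dimer model. In *Perplexing Problems in Probability*, 185–195. Birkhäuser.

Bowen, L. (2010a). Measure conjugacy invariants for actions of countable sofic groups. *J. Amer. Math. Soc.* **23**, 217–245.

Bowen, L. (2010b). Non-abelian free group actions: Markov processes, the Abramov–Rohlin formula and Yuzvinskii's formula. *Ergodic Theory Dynam. Systems* **30**, 1629–1663.

Bowen, L. (2019). Finitary random interlacements and the Gaboriau–Lyons problem. *Geom. Funct. Anal.* **29**, 659–689.

Bowen, L. (2020). Examples in the entropy theory of countable group actions. *Ergodic Theory Dynam. Systems* **40**, 2593–2680.

Georgii, H.-O. (2011). *Gibbs Measures and Phase Transitions*, second edition. De Gruyter.

Grimmett, G. (2006). *The Random-Cluster Model*. Springer.

Häggström, O., Jonasson, J., and Lyons, R. (2002). Coupling and Bernoullicity in random-cluster and Potts models. *Bernoulli* **8**, 275–294.

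Hayes, B. (2021). Harmonic models and Bernoullicity. *Compos. Math.* **157**.

Keane, M. and Smorodinsky, M. (1979). Bernoulli schemes of the same entropy are finitarily isomorphic. *Ann. of Math.* **109**, 397–406.

Kechris, A.S. (2010). *Global Aspects of Ergodic Group Actions*. Amer. Math. Soc.

Kieffer, J.C. (1984). A simple development of the Thouvenot relative isomorphism theory. *Ann. Probab.* **12**, 204–211.

Lind, D. and Schmidt, K. (2022). New examples of Bernoulli algebraic actions. *Ergodic Theory Dynam. Systems* **42**.

Lyons, R. (2003). Determinantal probability measures. *Publ. Math. Inst. Hautes Études Sci.* **98**, 167–212.

Lyons, R. (2017). Factors of IID on trees. *Combin. Probab. Comput.* **26**, 285–300.

Lyons, R. and Nazarov, F. (2011). Perfect matchings as IID factors on non-amenable groups. *European J. Combin.* **32**, 1115–1125.

Lyons, R. and Thom, A. (2016). Invariant coupling of determinantal measures on sofic groups. *Ergodic Theory Dynam. Systems* **36**, 574–607.

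Meesschaert, N., Raum, S., and Vaes, S. (2013). Stable orbit equivalence of Bernoulli actions of free groups and isomorphism of some of their factor actions. *Expo. Math.* **31**, 274–294.

Nam, D., Sly, A., and Zhang, L. (2022). Ising model on trees and factors of IID. *Comm. Math. Phys.* **389**, 1009–1046.

OpenAI (2026a). The free uniform spanning forest is a factor of IID. Preprint, github.com/openai/math.

OpenAI (2026b). The sharp factor-of-IID threshold for the free Ising model on regular trees. Preprint, github.com/openai/math.

Ornstein, D.S. (1970). Factors of Bernoulli shifts are Bernoulli shifts. *Adv. Math.* **5**, 349–364.

Ornstein, D.S. and Weiss, B. (1987). Entropy and isomorphism theorems for actions of amenable groups. *J. Analyse Math.* **48**, 1–141.

Popa, S. (2006). Some computations of 1-cohomology groups and construction of non-orbit-equivalent actions. *J. Inst. Math. Jussieu* **5**, 309–332.

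Seward, B. (2022). Bernoulli shifts with bases of equal entropy are isomorphic. *J. Mod. Dyn.* **18**, 345–362.

Stepin, A.M. (1975). Bernoulli shifts on groups. *Dokl. Akad. Nauk SSSR* **223**, 300–302.

Thouvenot, J.-P. (1975). Quelques propriétés des systèmes dynamiques qui se décomposent en un produit de deux systèmes dont l'un est un schéma de Bernoulli. *Israel J. Math.* **21**, 177–207.
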